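\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathbb{T}}}
\def\Sph{{\mathbb{S}}}
\def\ep{\varepsilon}
\def\cJ{{\mathcal J}}
\def\free{{\mathrm{free}}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Polynomial growth of Sobolev norms for\\
Schr\"odinger equations on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On flat tori and on the round sphere, Sobolev norms of solutions to a linear
Schr\"odinger equation with a smooth bounded time-dependent potential grow more
slowly than any power of time. We show that this bound, due on the torus to
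Bourgain, does not extend to all closed surfaces. Every closed surface carries a
smooth metric and a real potential, tending to zero with all its derivatives,
for which generic smooth solutions grow polynomially along a sequence of times.
The metric can be taken arbitrarily $C^\infty$-close to the round sphere or to
any flat torus. In a setup resembling that of Ito and Nakamura, we compare the
Laplacian with a one-dimensional free operator whose evolution leaves the
transversal variables fixed. We then choose the metric so that the transversal
motion has a highly degenerate separatrix.
\end{abstract}

\section{Introduction}

Our subject is the long time behavior of solutions to
\begin{align}
i\frac{\partial}{\partial t}u(t,x)=(-\triangle_g+V(t,x))u(t,x),\quad
u(0,\cdot)=u_0,
\label{eq:S}
\end{align}
on a closed surface, i.e., a compact two-dimensional Riemannian manifold $(M,g)$
without boundary. We call $V$ \textit{admissible}\/ if
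$V\in C^\infty(\R\times M;\R)$ and $V$ is bounded together with each of its
derivatives in $(t,x)$. The $L^2$-norm of $u(t)$ is constant, and the higher
Sobolev norms measure the transfer of mass to high frequencies.

Bourgain \cite{B2} proved that on the standard torus, for every admissible $V$,
\begin{align}
\|u(t)\|_{H^s}\le C_{s,\gamma}\langle t\rangle^{\gamma}\|u_0\|_{H^s}
\quad\mbox{for all } s,\gamma>0.
\label{eq:B}
\end{align}
The same bound is now known on flat tori, on Zoll surfaces and on many surfaces
of revolution. The proofs depend on the special structure of the spectrum, and
leave open whether (\ref{eq:B}) holds on every closed surface. We answer this
question in the negative.

\begin{definition}
For $0<\delta<1$ and an integer $n\ge1$, let ${\mathcal B}_{\delta,n}$ be the
quotient of $\{x\in\Sph^2;\ |x_3|<\delta\}$, with the round metric, by the
rotation through $2\pi/n$ about the $x_3$-axis. We say $(M,g_0)$ contains a
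\textit{round band} if, after $g_0$ is multiplied by a positive constant, an open
subset of $M$ is isometric to some ${\mathcal B}_{\delta,n}$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $(M,g_0)$ be a closed surface containing a round band. In any
$C^\infty$-neighborhood of $g_0$ there is a metric $g$, conformal to $g_0$ and
equal to it outside the band, with the following property. There exists an
admissible $V$, tending to $0$ as $|t|\to\infty$ with all its derivatives, such
that for $u_0$ in a residual subset of $C^\infty(M)$ the solution to
(\ref{eq:S}) satisfies
\begin{align*}
\limsup_{t\to+\infty}\frac{\log\|u(t)\|_{H^s}}{\log t}\ge\frac{s}{20}
\quad\mbox{for all } s>0.
\end{align*}
In particular, (\ref{eq:B}) fails on $(M,g)$ for every $s>0$.
\end{theorem}

\noindent
{\bf Remarks 1.}\
Every closed surface has a metric containing a round band, since it contains an
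annulus. Hence every closed surface has a metric for which (\ref{eq:B}) fails.

\noindent
{\bf 2.}\
The round sphere contains a round band. A flat torus contains a cylinder with
metric $dx^2+dy^2$, $y\in\R/l\Z$. Replacing this near $x=0$, by means of a fixed
cutoff, with $dx^2+\cos^2(2\pi x/(nl))dy^2$, we create a round band, and the change
tends to $0$ in $C^\infty$ as $n\to\infty$. Thus on the round sphere and on every
flat two-torus, (\ref{eq:B}) is destroyed by arbitrarily small smooth
perturbations of the metric.

\noindent
{\bf 3.}\
Two is the lowest possible dimension, because (\ref{eq:B}) holds on the circle.
It is also a borderline case. Within polynomial time, an admissible potential
effectively couples an energy $E$ only to energies within $E^{o(1)}$ of it, while
the mean spacing of eigenvalues on a surface is of order one. So a cascade has to
pass through $E^{1-o(1)}$ of the $O(E)$ states of energy below $E$.

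\noindent
{\bf 4.}\
We do not claim that the exponent $1/20$ is optimal. The lower bound is obtained
along a sequence of times, and the construction does not give an analytic metric.

\medskip
After \cite{B2}, the bound (\ref{eq:B}) was proved by Delort \cite{D1} for Zoll
manifolds and certain surfaces of revolution, and by Berti and Maspero \cite{BM}
for all flat tori. Unbounded perturbations on Zoll manifolds were treated in
\cite{BGMR}. The most general result we know is that of Bambusi and Langella
\cite{BL}, for globally integrable systems satisfying the steepness condition of
Nekhoroshev. On an arbitrary closed manifold a polynomial upper bound is
available, see Maspero and Robert \cite{MR}.

In the other direction, Bourgain \cite{B1} and Chabert \cite{Ch} constructed
potentials on tori producing growth of logarithmic type. Polynomial growth is
known for pseudodifferential perturbations of operators with constant spectral
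gaps, such as harmonic oscillators (\cite{D2}, \cite{M}, \cite{LMR}). It is also
known on tori for random potentials outside the admissible class (\cite{EKS},
\cite{HSS}). We know of no earlier example of polynomial growth for (\ref{eq:S})
on a closed surface with an admissible potential.

Our setup resembles that of Ito and Nakamura \cite{IN}. To describe
singularities on a scattering manifold, they compare the Schr\"odinger operator,
through an identification operator $J$, with $-\partial_r^2$ on
$\R\times\partial M$. This reference operator does not move the transversal
variables, and since it is quadratic, its effect on Weyl symbols is computed
without error. We use a similar comparison, with the half-lines going to infinity
replaced by the closed geodesics of a round band. In \cite{IN} the remaining
transversal motion converges. Here it persists, and we can prescribe its
Hamiltonian by changing the metric. We take the Hamiltonian
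\begin{align}
\xi\sin^k(n\varphi)+\xi^{k+1},\qquad k \mbox{ large and even}.
\label{eq:model}
\end{align}
Its orbits near the separatrix $\xi=0$ pass the zeros of $\sin n\varphi$
very slowly, which makes the eigenvalues very dense. Away from these zeros the
same orbits lie very close to each other, which allows a potential of low
frequency to couple the eigenfunctions.

We borrow the averaging method of Weinstein \cite{W}, the use of the
geodesic Radon transform to deform the sphere from Guillemin \cite{G}, and the
quantized action-angle variables of Colin de Verdi\`ere \cite{CdV}. Chains of
coupled eigenstates are familiar in quantum control \cite{BCCS}, and random
forcing is used for energy growth in \cite{EKS}.

Section~2 sets up the reference system and constructs the perturbation of the
metric. In Section~3 we study the quantization of (\ref{eq:model}), and obtain a
long chain of coupled quasimodes (Proposition~\ref{chain}). In Section~4 we show
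that such a chain yields transport to high frequencies, and deduce
Theorem~\ref{main}.

\section{Classical trajectories and reference system}

Rescaling $g_0$, $t$ and $V$, we may assume ${\mathcal B}_{\delta,n}\subset M$.
We write $\triangle=\triangle_{g_0}$ and ${\mathcal H}=L^2(M,g_0)$, with inner
product linear in the first entry. If $g=\beta^{-2}g_0$, then
$\triangle_g=\beta^2\triangle$, and $u=\beta v$ turns (\ref{eq:S}) into
\begin{align}
i\partial_tv=(H_\beta+V)v,\qquad H_\beta=-\beta\triangle\beta
\quad\mbox{on }{\mathcal H}.
\label{eq:Sv}
\end{align}
Multiplication by $\beta$ is an isomorphism of each $H^s(M)$, so we work with
(\ref{eq:Sv}).

Let $\phi$ be the longitude on $\Sph^2$, and $R_\varphi$ the rotation through
$\varphi$ about the $x_3$-axis. We set
\begin{align*}
\T=\R/(2\pi/n)\Z,\qquad M_\free=(\R/2\pi\Z)\times\T,\qquad
H_0=D_\theta(D_\theta+1),
\end{align*}
where $(\theta,\varphi)\in M_\free$ and $D=-i\partial$. The dual variables are
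$(\tau,\mu)$. For $0<\mu<\tau$ and $\varsigma=\mu/\tau$ we put
\begin{align*}
X=R_\varphi\bigl(\cos\theta,\ \varsigma\sin\theta,\
\sqrt{1-\varsigma^2}\sin\theta\bigr),\qquad
\kappa(\theta,\varphi,\tau,\mu)=(X,\tau\partial_\theta X).
\end{align*}
The curve $\theta\mapsto X$ is the great circle of height
$\lambda=\sqrt{1-\varsigma^2}$ that crosses the equator upward at longitude
$\varphi$. Since $\tau\partial_\theta X\cdot dX=\tau d\theta+\mu d\varphi$, the
map $\kappa$ is an injective homogeneous canonical transformation. We define
$\sigma\in(0,1)$ by $\sqrt{1-\sigma^2}=\delta/2$, and write
\begin{align*}
\xi=\mu/\tau-\sigma,\qquad
\Gamma_\eta=\{(\theta,\varphi,\tau,\mu);\ \tau>0,\ |\xi|<\eta\}.
\end{align*}
We fix $\eta_0>0$ so that $\delta/4<\lambda<3\delta/4$ for $|\xi|\le3\eta_0$.

Let ${\mathcal F}$ be the space of real smooth functions compactly supported in
the part $\delta/4<x_3<3\delta/4$ of the band which are trigonometric
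polynomials in $\phi$. We first show that their averages along the trajectories
have arbitrary jets at $\xi=0$.

\begin{lemma}\label{jets}
For any real trigonometric polynomials $P_0,\dots,P_N$ on $\T$ there is
$f\in{\mathcal F}$ such that
\begin{align*}
\frac1{2\pi}\int_0^{2\pi}f(X)\,d\theta
=\sum_{j=0}^NP_j(\varphi)\xi^j+O(\xi^{N+1}).
\end{align*}
\end{lemma}
\textit{Proof.}
Let $f=f_m(x_3)e^{im\phi}$ with $m\in n\Z$ and
$f_m\in C_0^\infty((\delta/4,3\delta/4))$. At $\theta=\pi/2+t$, $|t|<\pi/2$, we
have $x_3=\lambda\cos t$ and $\phi=\varphi+\pi/2+\arctan(\varsigma^{-1}\tan t)$.
Hence the average equals
\begin{align*}
\frac{i^me^{im\varphi}}{\pi}\int f_m(x)\,\omega_m(x,\lambda)\,
(\lambda^2-x^2)_+^{-1/2}dx,
\end{align*}
where $\omega_m(\lambda\cos t,\lambda)=\cos(m\arctan(\varsigma^{-1}\tan t))$.
This expression is even and analytic in $t$, so $\omega_m$ is smooth near
$x=\lambda$, and $\omega_m(\lambda,\lambda)=1$. At $\lambda=\delta/2$ the $j$-th
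$\lambda$-derivative of the kernel is a distribution in $x$ whose leading
singularity is a nonzero multiple of $(\delta/2-x)_+^{-1/2-j}$. These
distributions are linearly independent, and thus take any prescribed values,
for $0\le j\le N$, on a suitable $f_m$. Since $\lambda$ is a local coordinate in
place of $\xi$, it remains to sum over $m$ and take the real part.
\hfill$\square$

\smallskip
Next we construct the identification operator (cf.\ \cite{CdV}).

\begin{lemma}\label{ident}
There is a classical Fourier integral operator
$J\colon L^2(M_\free)\to{\mathcal H}$ of order $0$, associated with
$\kappa|_{\Gamma_{3\eta_0}}$ and with range supported in the band, such that:
\begin{enumerate}
\item $D_\phi J=JD_\varphi$, and $\triangle J+JH_0$ is smoothing;
\item $J^*J=1$ microlocally on $\Gamma_{\eta_0}$, and $JJ^*=1$ microlocally on
$\kappa(\Gamma_{\eta_0})$.
\end{enumerate}
\end{lemma}
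\textit{Proof.}
On $\Sph^2$ the operator ${\mathcal N}=(-\triangle+1/4)^{1/2}-1/2$ has integer
spectrum, and $-\triangle={\mathcal N}({\mathcal N}+1)$. Let $v_0$ be the Dirac
mass at $(1,0,0)$, cut off by a classical pseudodifferential operator of order $0$
which is elliptic on $\kappa(\{\theta=\varphi=0,\ |\xi|\le2\eta_0\})$ and
microsupported close to this set. Put
\begin{align*}
J_0y=\int_0^{2\pi}\!\!\int_0^{2\pi}y(\theta,\varphi)\,
e^{-i\theta{\mathcal N}-i\varphi D_\phi}v_0\,d\theta d\varphi.
\end{align*}
Integration by parts gives ${\mathcal N}J_0=J_0D_\theta$ and
$D_\phi J_0=J_0D_\varphi$. The group $e^{-i\theta{\mathcal N}}$ is an elliptic
Fourier integral operator associated with the geodesic flow, with $\theta$
included among the variables \cite{DG}. Therefore $J_0$ is a Fourier integral
operator of order $0$ associated with $\kappa$, elliptic on $\Gamma_{2\eta_0}$.

If $y$ is a function on $M_\free$, then $J_0y$ descends to the quotient of
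$\Sph^2$. The pseudodifferential operator $J_0^*J_0$ commutes with translations,
so it is a Fourier multiplier. We multiply $J_0$ on the right by a Fourier
multiplier which equals $(J_0^*J_0)^{-1/2}$ at large frequencies in
$\Gamma_{\eta_0}$. We multiply it on the left by a function of $x_3$ supported in
the band and equal to $1$ for $|x_3|\le3\delta/4$, which changes it only by a
smoothing operator. The resulting $J$ satisfies \textit{1.}\ and the first part of
\textit{2.} The second part follows since a left parametrix of an elliptic Fourier
integral operator is also a right parametrix.
\hfill$\square$

\smallskip
We now fix an even integer $k\ge10$, and put
\[a(\varphi)=\sin^k(n\varphi).\]
Pseudodifferential operators on $M_\free$ are written as Weyl quantizations
$A^{\mathrm w}$ of periodic symbols. Since $H_0$ is quadratic, we have exactly
\begin{align}
i[H_0,A^{\mathrm w}]=((2\tau+1)\partial_\theta A)^{\mathrm w}.
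\label{eq:exact}
\end{align}

\begin{proposition}\label{normal}
There are $f_j\in{\mathcal F}$ and self-adjoint classical pseudodifferential
operators $B_j$ of order $1$, $1\le j\le100k$, such that
\begin{align*}
f_\ep=\sum_j\ep^jf_j,\qquad
U_\ep=e^{i\ep B_1}e^{i\ep^2B_2}\cdots e^{i\ep^{100k}B_{100k}}
\end{align*}
satisfy, for $0\le\ep\le1$ and modulo uniformly smoothing operators,
\begin{align}
U_\ep^*(1+J^*f_\ep J)H_0(1+J^*f_\ep J)U_\ep
=H_0+\ep Z_\ep^{\mathrm w}+\ep^{100k}{\mathcal R}_\ep.
\label{eq:nf}
\end{align}
Here ${\mathcal R}_\ep$ is a bounded family of operators of order $2$, and
$Z_\ep$ is a real classical symbol of order $2$, independent of $\theta$,
polynomial in $\ep$, and a trigonometric polynomial in $\varphi$. On
$\Gamma_{\eta_0}$ it has the form
\begin{align*}
Z_\ep=\tau^2\bigl(a(\varphi)\xi+\xi^{k+1}+\xi^{k+2}F(\varphi,\xi;\ep)
+\tau^{-1}G(\varphi,\xi;\ep,\tau)\bigr),
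\end{align*}
with $F$ smooth and $G=G_0(\varphi,\xi;\ep)+O(\tau^{-1})$ in $C^\infty$.
\end{proposition}
\textit{Proof.}
By Egorov's theorem the left-hand side of (\ref{eq:nf}) is a smooth family of
classical operators of order $2$. Its $j$-th Taylor coefficient in $\ep$ is
\begin{align*}
i[H_0,B_j]+\bigl(J^*f_jJH_0+H_0J^*f_jJ+Y_j\bigr).
\end{align*}
Here $Y_1=0$, and $Y_j$ is a symmetric operator of order $2$, formed by products
and commutators from $H_0$ and from $J^*f_iJ$, $B_i$ with $i<j$. Inductively,
and modulo smoothing operators, its symbol is a real trigonometric polynomial in
$\varphi$ supported in $\overline{\Gamma_{3\eta_0}}$. The same is true of
$J^*fJ$ for $f\in{\mathcal F}$, because $D_\phi J=JD_\varphi$.

Let $A_j$ be the symbol of the operator in parentheses, and $\bar A_j$ its mean
over $\theta$. On $\Gamma_{\eta_0}$ the function $f_j$ contributes
$2\tau^2f_j(X)$ to the principal part of $A_j$. By Lemma~\ref{jets} we can choose
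$f_j$ so that the principal part of $\tau^{-2}\bar A_j$ is
$a\xi+\xi^{k+1}+O(\xi^{k+2})$ for $j=1$, and $O(\xi^{k+2})$ for $j\ge2$. We then
let $B_j$ have the symbol
\[-(2\tau+1)^{-1}\int_0^\theta(A_j-\bar A_j)\,d\theta.\]
By (\ref{eq:exact}) the $j$-th coefficient becomes $\bar A_j^{\mathrm w}$.
Taylor's formula gives (\ref{eq:nf}) with $Z_\ep=\sum_j\ep^{j-1}\bar A_j$.
\hfill$\square$

\smallskip
Let $\beta_0$ be any positive smooth function on $M$ equal to $1$ on the band. We
set
\[H=H_{\beta_0+f_\ep},\qquad \cJ=JU_\ep.\]
The operator $\cJ$ is associated with a canonical transformation that depends
smoothly on $\ep$ and equals $\kappa$ at $\ep=0$. We denote its projection to $M$
by $X_\ep$.

\section{Microlocal analysis near the separatrix}

We introduce a large parameter $\Lambda$. Throughout this section $\ep$ and the
integer $\ell$ satisfy
\begin{align}
\Lambda^{-1/k}\le\ep\le2\Lambda^{-1/k},\qquad
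\tfrac12\Lambda^{4/k}\le\ell\le2\Lambda,
\label{eq:range}
\end{align}
and we put
\[h=\ell^{-1},\qquad r=(h/\ep)^{1/(k+1)}.\]
Then $r\to0$ as $\Lambda\to\infty$, and
\begin{align*}
h=\ep r^{k+1},\qquad h\le2\ep^4,\qquad hr^{-4}\le h^{1/2}.
\end{align*}
Constants may depend on $k$, $\beta_0$, the surface and the band. All estimates,
including those written with $o(1)$, are for $\Lambda\to\infty$ and are uniform in
the other parameters. Quantities of size $O(\Lambda^{-\infty})$ are called
\textit{negligible}. We write $A\asymp B$ if $A/B$ lies between two positive
constants.

For a symbol $A(\varphi,\xi)$ on $\T\times\R$ let
$\Op(A)=A^{\mathrm w}(\varphi,hD_\varphi-\sigma)$. Take a real
$\chi_0\in C_0^\infty((-3,3))$ equal to $1$ on $[-2,2]$, and set
\begin{align*}
q_0=a\xi+\xi^{k+1}+\chi_0(\xi/\eta)\xi^{k+2}F,\qquad
q=q_0+h\chi_0(\xi/\eta)G|_{\tau=\ell}.
\end{align*}
We fix $\eta<\eta_0/3$ so small that
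\begin{align}
\partial_\xi q_0\asymp a+\xi^k,\qquad\mbox{and hence}\qquad
q_0\asymp\xi(a+\xi^k).
\label{eq:mono}
\end{align}
The operators
\begin{align*}
Q_\ell=\Op(q),\qquad K_\ell=\ell(\ell+1)+\ep\ell^2Q_\ell
\end{align*}
are self-adjoint on $L^2(\T)$, with domain $H^{k+1}(\T)$ and compact resolvent.
Let $K$ act as $K_\ell$ on the sector $e^{i\ell\theta}L^2(\T)$ of $L^2(M_\free)$.

\begin{definition}
A vector $y\in L^2(M_\free)$ is \textit{localized} if it is a linear combination
of $e^{i(\ell\theta+m\varphi)}$ with $\ell$ as in (\ref{eq:range}) and
$|m/\ell-\sigma|\le\eta$.
\end{definition}

On localized vectors $K=H_0+\ep Z_\ep^{\mathrm w}$, smoothing operators are
negligible, and $\ep^{100k}{\mathcal R}_\ep=O(\Lambda^{-98})$. Hence
Lemma~\ref{ident} and Proposition~\ref{normal} give, for localized unit vectors
$y$ and $y'$,
\begin{align}
(\cJ y,\cJ y')=(y,y')+O(\Lambda^{-\infty}),\qquad
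\|H\cJ y-\cJ Ky\|=O(\Lambda^{-98}).
\label{eq:transfer}
\end{align}

We shall also use the following consequence of semiclassical ellipticity. If
$\nu=o(1)$, then $|q-\nu|\ge C^{-1}\langle\xi\rangle^{k+1}$ outside any fixed
neighborhood of $\xi=0$. Therefore, for fixed $0<\eta'<\eta''$:
\begin{itemize}
\item[(E)] If $w$ and $(Q_\ell-\nu)w$ have norms $O(\Lambda^C)$, and the Fourier
components of $(Q_\ell-\nu)w$ in $|\xi|\ge\eta'$ are negligible, then those of
$w$ in $|\xi|\ge\eta''$ are negligible in the graph norm of $Q_\ell$.
\end{itemize}

We study the eigenvalues of $K_\ell$ in
\[I_\ell=\{\ell(\ell+1)+c\ell;\ 1\le c\le9\}.\]
The energy $\ell(\ell+1)+c\ell$ corresponds to the value $cr^{k+1}$ of $Q_\ell$.
Note that consecutive intervals $I_\ell$ overlap.

\begin{theorem}\label{spec}
For large $\Lambda$ the following hold.
\begin{enumerate}
\item Every open subinterval of $I_\ell$ of length $\Lambda^{2/k}$ contains an
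eigenvalue of $K_\ell$.
\item Every eigenvalue $E=\ell(\ell+1)+c\ell\in I_\ell$ is simple, and has distance
at least $1$ from the rest of the spectrum of $K_\ell$.
\item Let $w$ be a normalized eigenfunction for $E$. There is
$\alpha\ge C^{-1}r^{k/2}$ such that, on any fixed closed arc $I\subset\T$ where
$a>0$,
\begin{align*}
\alpha^{-1}w=a^{-1/2}\exp\Bigl(i\ell\sigma\varphi
+i\int^\varphi\frac{c\ep^{-1}-G_0(\cdot,0;\ep)}{a}\Bigr)+o(1)
\quad\mbox{in }L^2(I),
\end{align*}
with a suitable real constant of integration.
\end{enumerate}
\end{theorem}

For the proof we reduce $Q_\ell-cr^{k+1}$ to an operator of first order. Put
\[d=r+|\sin n\varphi|+|\xi|.\]
If $m$ is a product of powers of $d$ and $r+|\xi|$, let $S_r(m)$ be the class of
symbols with $|\partial^\gamma A|\le C_\gamma r^{-|\gamma|}m$. After dividing both
variables by $r$, this is the usual semiclassical class with an order function,
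and with small parameter $hr^{-2}$. We use three standard facts
(\cite[Chapters 7, 8]{DS}; for periodic symbols see \cite[Section 5.3]{Z}).
If $A_j\in S_r(m_j)$, then $\Op(A_1)\Op(A_2)$ has symbol
$A_1A_2+\frac h{2i}\{A_1,A_2\}$ modulo $h^2r^{-4}S_r(m_1m_2)$. Symbols in $S_r(1)$
give uniformly bounded operators. If $A\in S_r(m)$ and $A\asymp m$, then $\Op(A)$
has an inverse with symbol in $S_r(1/m)$.

\begin{lemma}\label{factor}
For $1\le c\le9$ we have
\begin{align*}
q-cr^{k+1}=e_c(\varphi,\xi)\,(\xi-\xi_c(\varphi)),
\end{align*}
where $\xi_c>0$, $|\partial_\varphi^j\xi_c|\le C_jr^{1-j}$, $e_c\in S_r(d^k)$,
$e_c\asymp d^k$ and $e_c-a\in S_r((r+|\xi|)^k)$. The mean $\bar\xi_c$ of $\xi_c$
over $\T$ satisfies $\partial_c\bar\xi_c\ge C^{-1}r^2$.
\end{lemma}
\textit{Proof.}
Recall that $q-q_0=O(h)=o(r^{k+1})$. At a solution of $q=cr^{k+1}$ we thus have
$\xi(a+\xi^k)\asymp r^{k+1}$ by (\ref{eq:mono}). This gives
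\begin{align}
0<\xi\le Cr,\qquad \partial_\xi q\asymp a+\xi^k\asymp a+r^k.
\label{eq:root}
\end{align}
As $q\to\pm\infty$ for $\xi\to\pm\infty$, there is exactly one solution
$\xi_c(\varphi)$ for each $\varphi$.

Near a point $\varphi_0$ write $\varphi=\varphi_0+r\varphi'$ and $\xi=r\xi'$. The
function $(q-cr^{k+1})/(ra(\varphi_0)+r^{k+1})$ is bounded in $C^\infty$ on bounded
sets of $(\varphi',\xi')$, and by (\ref{eq:root}) its $\xi'$-derivative is bounded
below on its zero set for $|\varphi'|\le1$. Implicit differentiation gives the
bounds on $\xi_c$.

We have
\[e_c=\int_0^1\partial_\xi q(\varphi,\xi_c+t(\xi-\xi_c))\,dt.\]
The symbol estimates follow from $a\in S_r(d^k)$ and
$\partial_\xi q-a\in S_r((r+|\xi|)^k)$. By (\ref{eq:mono}), (\ref{eq:root}) and
$h=o(r^k)$ we get $e_c\asymp a+\xi_c^k+\xi^k\asymp d^k$. Finally,
$\partial_c\xi_c=r^{k+1}/\partial_\xi q$ is positive, and is at least $C^{-1}r$ for
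$|\varphi|\le r$.
\hfill$\square$

\smallskip
\noindent
\textit{Proof of Theorem \ref{spec}.}
The operator $\Theta_c=\Op(e_c^{-1/2})$ is symmetric, is invertible on smooth
functions and on distributions, and $\|\Theta_c\|\le Cr^{-k/2}$. Put
\begin{align*}
T_c=\Theta_c(Q_\ell-cr^{k+1})\Theta_c,\qquad
T_c^0=hD_\varphi-\sigma-\xi_c(\varphi).
\end{align*}
In the symbol of $T_c$ the two Poisson bracket terms cancel. Hence $T_c-T^0_c$
has symbol in $h^2r^{-4}S_r(r+|\xi|)$, and
\begin{align}
\|(T_c-T_c^0)v\|\le Ch^2r^{-4}\bigl(r\|v\|+\|T_c^0v\|\bigr).
\label{eq:rel}
\end{align}
In particular $T_c$ is self-adjoint on $H^1(\T)$. It depends continuously on $c$
as an operator from $H^1$ to $L^2$.

The eigenvalues of $T_c^0$ are simple, and they are the numbers
$\omega\in hn\Z-\sigma-\bar\xi_c$, with eigenfunctions
\begin{align}
v^0=\exp\Bigl(\frac ih\int^\varphi(\sigma+\xi_c+\omega)\Bigr).
\label{eq:v0}
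\end{align}
If $\zeta=O(h)$ and the distance of $\zeta$ from these eigenvalues is at least a
fixed multiple of $h$, then (\ref{eq:rel}) gives
$\|(T_c-T_c^0)(T_c^0-\zeta)^{-1}\|\le Chr^{-3}=o(1)$. We integrate the resolvents
over small circles. It follows that, in any window of size $O(h)$ about $0$, the
eigenvalues of $T_c$ are simple and correspond one-to-one to those of $T^0_c$.
Corresponding eigenvalues differ by $o(h)$, and their projections by $o(1)$.

\smallskip
\noindent
\textit{1.}
On the given subinterval $c$ varies by $h\Lambda^{2/k}$. By Lemma~\ref{factor},
$\bar\xi_c/h$ varies by at least $C^{-1}r^2\Lambda^{2/k}$, which tends to infinity
since $r\ge(2\Lambda)^{-1/(k+1)}$. So an eigenvalue of $T_c^0$ moves from $h/4$ to
$-h/4$. The corresponding eigenvalue of $T_c$ is continuous and changes sign.
Where it vanishes, $cr^{k+1}$ is an eigenvalue of $Q_\ell$.

\smallskip
\noindent
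\textit{2.}
Let $w$ belong to the spectral subspace of $K_\ell$ for $[E-1,E+1]$, and put
$v=\Theta_c^{-1}w$. Since $(\ep\ell^2)^{-1}=hr^{k+1}$,
\[\|T_cv\|\le\|\Theta_c\|^2hr^{k+1}\|v\|\le Chr\|v\|.\]
As $T_c$ has at most one eigenvalue in $[-h/4,h/4]$, the subspace has dimension
one.

\smallskip
\noindent
\textit{3.}
Up to a constant phase, $w=\alpha\Theta_cv$, where $T_cv=0$ and $v=v^0+o(1)$ in
$L^2$, with $\omega=o(h)$ in (\ref{eq:v0}). Here
$\alpha=\|\Theta_cv\|^{-1}\ge C^{-1}r^{k/2}$.

Let $\chi_1(\varphi)$ be smooth, equal to $1$ on $I$ and supported in $\{a>0\}$. By
Lemma~\ref{factor} the symbol of $\chi_1\Theta_c$ belongs to $S_r(1)$, and it
equals $\chi_1a^{-1/2}$ modulo $S_r(r+|\xi|)+hr^{-2}S_r(1)$. Since
$\|\Op(\xi)v^0\|=O(r)$, we obtain
\[\alpha^{-1}\chi_1w=\chi_1a^{-1/2}v^0+o(1).\]
On $I$ we have $\xi_c=O(h/\ep)$, and the equation $q=ch/\ep$ reads
\begin{align*}
a\xi_c/h=c\ep^{-1}-G_0(\varphi,0;\ep)+O(h\ep^{-1}+h^k\ep^{-k-1}).
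\end{align*}
The error is $o(1)$ because $h\le2\ep^4$.
\hfill$\square$

\smallskip
We now choose $\ep$ so as to separate the eigenvalues of different sectors.

\begin{lemma}\label{generic}
For large $\Lambda$ there is $\ep$ in the range (\ref{eq:range}) with the following
property. If $\Lambda^{4/k}\le\ell\le\Lambda$ and $0<|\ell'-\ell|\le2\ell^{1/2}$,
then every eigenvalue of $K_\ell$ in $I_\ell$ has distance at least $\Lambda^{-3}$
from the spectrum of $K_{\ell'}$.
\end{lemma}
\textit{Proof.}
$Q_\ell$ depends on $\ep$ through a polynomial with bounded coefficients. Its
eigenvalues therefore form analytic branches $\nu(\ep)$, with
$\partial_\ep\nu=(\Op(\partial_\ep q)w,w)$ for a normalized eigenfunction $w$
\cite[Chapter VII]{K}. Put $\tilde\xi=\xi\langle\xi\rangle^{-k-2}$. By
(\ref{eq:mono}) and the evenness of $k$,
\[C\tilde\xi q\pm\partial_\ep q\ge-C'h,\]
and the left-hand side is bounded with all derivatives. The sharp G\r{a}rding
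inequality gives
\begin{align}
|\partial_\ep\nu|\le C(|\nu|+h).
\label{eq:dnu}
\end{align}
In particular $|\nu|+h$ varies only by a factor $1+o(1)$ over the range of $\ep$.

Consider branches $E$ of $K_\ell$ and $E'$ of $K_{\ell'}$ which violate the
assertion for some $\ep$. Then $|E-\ell(\ell+1)|\le C\ell$ over the whole range,
and the corresponding $\nu$ and $\nu'$ are $O(\ell^{-1/2}\ep^{-1})=o(1)$. By
ellipticity $Q_\ell$ has $O(\ell)$ eigenvalues in $[-1,1]$. So for each $\ell$ there
are $O(\ell^{5/2})$ such pairs of branches.

Let $\Delta=\ell'(\ell'+1)-\ell(\ell+1)$, so that $|\Delta|\ge\ell$. By
(\ref{eq:dnu}),
\[\ep\partial_\ep E=(E-\ell(\ell+1))(1+O(\ep))+O(\ep^2\ell),\]
and similarly for $E'$. Wherever $|E-E'|\le1$ we therefore have
$\ep\partial_\ep(E-E')=\Delta(1+o(1))$. Hence $|E-E'|\le\Lambda^{-3}$ only on one
interval, of length $O(\Lambda^{-1/k-3}\ell^{-1})$. The total length of these
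intervals is at most
\[C\Lambda^{-1/k-3}\sum_{\ell\le\Lambda}\ell^{3/2}=o(\Lambda^{-1/k}),\]
so they do not cover the range of $\ep$.
\hfill$\square$

\smallskip
We fix this $\ep$, and define the function that will couple adjacent sectors. Let
$x_*$ be the point on the equator with longitude $\varphi_*=\pi/(2n)$. For each
$\xi$ its preimages under $X$ are $(\theta,\varphi)=(0,\varphi_*)$ and
$(\pi,\varphi_*-\pi)$, and $a=1$ at both. On a small fixed neighborhood $\Omega$ of
$x_*$ the map $X_\ep|_{\xi=0}$ has exactly two local inverses
$(\theta_1,\varphi_1)$ and $(\theta_2,\varphi_2)$, bounded in $C^\infty$ uniformly
for small $\ep$. The differentials $d\varphi_1$ and $d\varphi_2$ are uniformly
independent. Indeed, for $\ep=0$ their kernels at $x_*$ have the distinct
directions $(\sigma,\pm\sqrt{1-\sigma^2})$.

Let $\Phi$ denote a primitive of $1/a$ near $\varphi_*$ and near $\varphi_*-\pi$.
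Fix $\chi_\Omega\in C_0^\infty(\Omega)$ with $0\le\chi_\Omega\le1$ and
$\chi_\Omega(x_*)=1$, and set
\begin{align*}
W=\chi_\Omega\exp\bigl(i\theta_1+i\sigma\varphi_1-2i\ep^{-1}\Phi(\varphi_1)\bigr),
\qquad \tilde W=\cJ^*W\cJ.
\end{align*}
Then
\begin{align}
|W|\le1,\qquad \|W\|_{C^j}\le C_j\Lambda^{j/k}.
\label{eq:W}
\end{align}

At frequencies above $C^{-1}\Lambda^{4/k}$, the function $W$ is a symbol bounded
in H\"ormander's class $S^0_{3/4,1/4}$. In this class Egorov's theorem holds with
a remainder of order $-1/2$ \cite{H}. Thus, on localized vectors and up to
negligible errors, $W\cJ=\cJ\tilde W$, and $\tilde W$ acts as a pseudodifferential
operator with symbol bounded in $S^0_{3/4,1/4}$. On $\Gamma_{2\eta}$, at these
frequencies, the symbol equals $W\circ X_\ep$ modulo $S^{-1/2}_{3/4,1/4}$, and it
decreases rapidly away from the support of $W\circ X_\ep$. In particular,
$\tilde W$ moves a frequency in the sector $\ell$ by at most $\ell^{1/2}$, up to a
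negligible error. The same statements hold for $\overline W$ and $\tilde W^*$.

\begin{lemma}\label{couple}
Let $\Lambda^{4/k}\le\ell\le\Lambda-1$. Let $y,y'$ be normalized eigenfunctions of
$K$ in the sectors $\ell,\ell+1$, with eigenvalues $E\in I_\ell$,
$E'\in I_{\ell+1}$, and suppose $|E-E'|\le2\Lambda^{2/k}$. Then, for large
$\Lambda$,
\[|(\tilde Wy,y')|\ge\Lambda^{-1}.\]
\end{lemma}
\textit{Proof.}
By (E), $y$ and $y'$ are localized up to negligible errors. Let $\chi_1(\varphi)$
be supported near $\{\varphi_*,\varphi_*-\pi\}$ and equal to $1$ near the support
of $W\circ X_\ep$ in $\Gamma_{2\eta}$. Replacing $y,y'$ by $\chi_1y,\chi_1y'$
changes the matrix element negligibly. By Theorem~\ref{spec},
\begin{align*}
\chi_1y=\alpha\bigl(e^{i\ell(\theta+\sigma\varphi)}A+o(1)\bigr),\qquad
\chi_1y'=\alpha'\bigl(e^{i(\ell+1)(\theta+\sigma\varphi)}A'+o(1)\bigr)
\end{align*}
in $L^2$, where $\alpha\alpha'\ge C^{-1}r^k$. The $j$-th derivatives of the
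amplitudes $A(\varphi)$, $A'(\varphi)$ are $O(\ep^{-j})=O(\ell^{j/4})$.

The values $c,c'$ corresponding to $E,E'$ satisfy
$c-c'=2+O(\Lambda^{2/k}/\ell)=2+o(\ep)$. Hence, on each arc,
\[A\overline{A'}=e^{i\gamma}\chi_1^2a^{-1}e^{2i\Phi/\ep}+o(1),\]
with a real constant $\gamma$ depending on the arc. On
$e^{i\ell(\theta+\sigma\varphi)}A$ the operator $\tilde W$ acts as multiplication
by $W\circ X_\ep|_{\xi=0}$, with an error $O(\ell^{-1/2})$. Since $\tilde W$ is
uniformly bounded, we obtain
\begin{align*}
\frac{(\tilde Wy,y')}{\alpha\alpha'}
=\int_{M_\free}(W\circ X_\ep|_{\xi=0})\,
e^{i\gamma-i\theta-i\sigma\varphi+2i\Phi(\varphi)/\ep}\,
\frac{d\theta d\varphi}{a(\varphi)}+o(1).
\end{align*}
On the first sheet over $\Omega$ the integrand has constant phase, and the
integral has modulus at least $C^{-1}$. On the second sheet it has the phase
$2(\Phi(\varphi_2)-\Phi(\varphi_1))/\ep$, which has no critical point, and the
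integral is $O(\ep)$. It remains to note that
$r^k\ge(\ep\ell)^{-1}\ge\frac12\Lambda^{-1+1/k}$.
\hfill$\square$

\begin{proposition}\label{chain}
Let $L=\lfloor\Lambda^{2-3/k}\rfloor$. For large $\Lambda$ there are unit vectors
$\psi_0,\dots,\psi_L\in C^\infty(M)$ and real numbers $E_0,\dots,E_L$ with the
following properties:
\begin{enumerate}
\item $\|\psi_0\|_{H^N}\le C_N\Lambda^{4N/k}$ for all $N\ge0$, and
$(\psi_i,\psi_j)=O(\Lambda^{-90})$ for $i\ne j$.
\item $\|(H-E_i)\psi_i\|=O(\Lambda^{-90})$ and $|E_{i+1}-E_i|\le2\Lambda^{2/k}$.
\item For $i<L$, denote the pairs $(\psi_i,E_i)$ and $(\psi_{i+1},E_{i+1})$, in a
suitable order, by $(\psi,E)$ and $(\psi',E')$. Then
\begin{align}
\begin{split}
W\psi&=b\psi'+(H-E')z+O(\Lambda^{-90}),\\
\overline W\psi'&=\bar b\psi+(H-E)z'+O(\Lambda^{-90})
\end{split}
\label{eq:link}
\end{align}
in ${\mathcal H}$, where $\Lambda^{-1}\le|b|\le C$, and $z,z'\in C^\infty(M)$
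satisfy $\|z\|+\|z'\|\le C\Lambda^3$.
\end{enumerate}
\end{proposition}
\textit{Proof.}
Put $A_i=(\Lambda^{4/k}+4)^2+i\Lambda^{2/k}$, and let $\ell_i$ be the integer with
\[\ell_i\equiv i\pmod2,\qquad \ell_i+2\le\sqrt{A_i}<\ell_i+4.\]
Then $\Lambda^{4/k}\le\ell_i\le\Lambda$, $\ell_{i+1}-\ell_i=\pm1$ and
$(A_i,A_{i+1})\subset I_{\ell_i}$. By Theorem~\ref{spec}, $K$ has a normalized
eigenfunction $y_i$ in the sector $\ell_i$ with eigenvalue $E_i\in(A_i,A_{i+1})$.
The $y_i$ are orthogonal. By (E) we may remove their Fourier components in
$|\xi|\ge\eta/4$ with a negligible error in the graph norm. We apply $\cJ$ to the
truncated vectors and normalize, and call the results $\psi_i$. Then \textit{1.}\
and \textit{2.}\ follow from (\ref{eq:transfer}) and the boundedness of $\cJ$ on
Sobolev spaces.

For \textit{3.}, order $y_i,y_{i+1}$ as $y,y'$, in the sectors $\ell,\ell+1$, and
put $b=(\tilde Wy,y')$. Lemma~\ref{couple} gives the lower bound on $|b|$. The
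vector $\tilde Wy-by'$ is orthogonal to $y'$. Up to a negligible error it lies in
the sectors $\ell''$ with $|\ell''-\ell|\le\ell^{1/2}$, and has frequencies in
$|\xi|\le\eta/2$. On the orthogonal complement of $y'$ in the sum of these sectors,
$K-E'$ has an inverse of norm at most $\Lambda^3$, by Theorem~\ref{spec} and
Lemma~\ref{generic}. Thus
\[\tilde Wy=by'+(K-E')\tilde z+O(\Lambda^{-\infty}),\qquad
\|\tilde z\|\le C\Lambda^3.\]
In each of these sectors $K-E'$ is a multiple of $Q_{\ell''}-\nu$ with
$\nu=O(\ell^{-1/2}\ep^{-1})=o(1)$. By (E) we may therefore take $\tilde z$
localized. Applying $\cJ$ and using (\ref{eq:transfer}), we obtain the first line
of (\ref{eq:link}) with $z=\cJ\tilde z$. The same argument for $\tilde W^*y'$ gives
the second line.
\hfill$\square$

\section{Proof of Main Theorem}

We first obtain transport over a finite time interval. Let $\Pi_\Lambda$ be the
spectral projection of $-\triangle$ for $[0,\Lambda^{2-4/k}]$.

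\begin{proposition}\label{stage}
Let $H$ and $\psi_0$ be as in Proposition~\ref{chain}. For large $\Lambda$ there
are $t_*\in[0,2\Lambda^{20}]$ and a real $V\in C_0^\infty((0,t_*)\times M)$ with
$\|V\|_{C^k}\le C\Lambda^{-1}$ such that the solution to $i\partial_tv=(H+V)v$,
$v(0)=\psi_0$, satisfies
\begin{align}
\|\Pi_\Lambda v(t_*)\|<1/2.
\label{eq:stage}
\end{align}
\end{proposition}
\textit{Proof.}
Let $\chi\ge0$ be a fixed bump function, rescaled so that it is supported in
$(0,\Lambda^{-3/k})$ and $\int\chi\,dt=1$. Let ${\mathsf U}_1$ and ${\mathsf U}_2$
be the propagators over $[0,1]$ for the potentials
\[\Lambda^{-5}\chi(t)\,\mathrm{Re}\,W,\qquad\Lambda^{-5}\chi(t)\,\mathrm{Im}\,W.\]
By (\ref{eq:W}) their $C^k$-norms are $O(\Lambda^{-5+3(k+1)/k})=O(\Lambda^{-1})$.
Let ${\mathsf U}$ be a random unitary operator which equals, with probability
$1/3$ each, ${\mathsf U}_1$, ${\mathsf U}_2$, or $e^{-itH}$ with $t$ uniformly
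distributed in $[0,2]$. Any product of $j$ values of ${\mathsf U}$ is the
propagator, over a time at most $2j$, for a potential with the required bound.

Let $\rho_0$ be the orthogonal projection onto $\psi_0$, and put
\begin{align*}
{\mathcal E}(A)={\mathbb E}[{\mathsf U}A{\mathsf U}^*],\qquad
\vartheta=1-\Lambda^{-20},\qquad
\rho=(1-\vartheta)\sum_{j=0}^\infty\vartheta^j{\mathcal E}^j(\rho_0).
\end{align*}
Then $\rho\ge0$ and $\tr\rho=1$. We write $p_i=(\rho\psi_i,\psi_i)$. Taking the
Hilbert--Schmidt inner product of
$\rho-\vartheta{\mathcal E}(\rho)=(1-\vartheta)\rho_0$ with $\rho$, we find
\begin{align}
(1-\vartheta)\|\rho\|_{HS}^2
+\frac\vartheta2\,{\mathbb E}\|[{\mathsf U},\rho]\|_{HS}^2=(1-\vartheta)p_0.
\label{eq:energy}
\end{align}
In particular ${\mathbb E}\|[{\mathsf U},\rho]\|_{HS}^2\le4\Lambda^{-20}$. The
function $\omega(t)=\|[e^{itH},\rho]\|_{HS}$ is even and satisfies
$\omega(t)\le\omega(t')+\omega(t+t')$. Integrating over $t'\in[0,1]$, we get
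$\omega(t)\le2\int_0^2\omega$ for $|t|\le1$. Hence
\begin{align}
\|[{\mathsf U}_1,\rho]\|+\|[{\mathsf U}_2,\rho]\|
+\sup_{|t|\le1}\|[e^{itH},\rho]\|\le C\Lambda^{-10}.
\label{eq:comm}
\end{align}

We show that $p_i$ is almost independent of $i$. In the interaction picture,
\begin{align*}
e^{iH}{\mathsf U}_1=1-i\Lambda^{-5}\int\chi(t)e^{itH}(\mathrm{Re}\,W)e^{-itH}dt
+O(\Lambda^{-10})
\end{align*}
in operator norm, and likewise for ${\mathsf U}_2$. By (\ref{eq:comm}),
\begin{align*}
\Bigl\|\Bigl[\rho,\int\chi(t)e^{itH}We^{-itH}dt\Bigr]\Bigr\|\le C\Lambda^{-5}.
\end{align*}
We take the matrix element between $\psi$ and $\psi'$ of (\ref{eq:link}). By
(\ref{eq:comm}) and the quasimode property it equals
\[([\rho,W]\psi,\psi')\int\chi(t)e^{it(E'-E)}dt+O(\Lambda^{-10}).\]
The integral is $1+O(\Lambda^{-1/k})$, so $([\rho,W]\psi,\psi')=O(\Lambda^{-5})$.
On the other hand, (\ref{eq:link}) gives
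\begin{align}
\begin{split}
([\rho,W]\psi,\psi')={}&b\bigl((\rho\psi',\psi')-(\rho\psi,\psi)\bigr)\\
&+((H-E')z,\rho\psi')-(\rho\psi,(H-E)z')+O(\Lambda^{-90}).
\end{split}
\label{eq:pop}
\end{align}
Note that $\|(H-E')z\|\le C$ by (\ref{eq:link}), and that by (\ref{eq:comm})
\[\|(e^{it(H-E')}-1)\rho\psi'\|\le C\Lambda^{-10},\qquad |t|\le1.\]
Therefore
\begin{align*}
((H-E')z,\rho\psi')
&=\int_0^1(e^{it(H-E')}(H-E')z,\rho\psi')\,dt+O(\Lambda^{-10})\\
&=-i\bigl(z,(e^{-i(H-E')}-1)\rho\psi'\bigr)+O(\Lambda^{-10})=O(\Lambda^{-7}).
\end{align*}
The term with $z'$ is estimated in the same way. Since $|b|\ge\Lambda^{-1}$, we
conclude from (\ref{eq:pop}) that $|p_{i+1}-p_i|\le C\Lambda^{-4}$. As
$L^2\Lambda^{-4}\to0$, this gives $p_i\ge p_0-1/L$ for all $i\le L$.

The Gram matrix of the $\psi_i$ has norm at most $2$, so $\sum_ip_i\le2$. Hence
$p_0\le3/L$, and (\ref{eq:energy}) yields $\|\rho\|_{HS}^2\le3/L$. By Weyl's law
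$\Pi_\Lambda$ has rank $O(\Lambda^{2-4/k})$. Thus
\begin{align*}
\tr(\Pi_\Lambda\rho)\le\|\Pi_\Lambda\|_{HS}\|\rho\|_{HS}\le C\Lambda^{-1/(2k)}.
\end{align*}
The terms with $j\le\Lambda^{20}$ carry at least half of the weight in the
definition of $\rho$. For one of them
$\tr(\Pi_\Lambda{\mathcal E}^j(\rho_0))<1/4$. This trace is the expectation of
$\|\Pi_\Lambda v\|^2$, where $v$ is obtained from $\psi_0$ by applying $j$
independent copies of ${\mathsf U}$. Some realization therefore satisfies
(\ref{eq:stage}).
\hfill$\square$

\smallskip
Proposition~\ref{stage} can be iterated, for the following two reasons. First,
$f_\ep\to0$ in $C^\infty$ as $\Lambda\to\infty$, and $f_\ep$ vanishes on the
thinner round band ${\mathcal B}_{\delta/4,n}$. Second, with $\Lambda$, $V$, $t_*$
and $\psi_0$ fixed, (\ref{eq:stage}) persists under $C^2$-small changes of $\beta$.
This follows from Duhamel's formula, since $v$ is smooth and
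$\|(H_{\beta'}-H_\beta)v\|\le C\|\beta'-\beta\|_{C^2}\|v\|_{H^2}$ for $\beta'$ near
$\beta$.

Put $k_j=2j+8$ and $s_1=1$. For $j=1,2,\dots$ we apply the preceding construction
with $k=k_j$, with the band ${\mathcal B}_{4^{1-j}\delta,n}$, and with
$\beta_0=1+\sum_{i<j}f^{(i)}$. For a parameter $\Lambda_j$ it produces a
perturbation $f^{(j)}$, a time $t_j\le2\Lambda_j^{20}$, a potential $V_j$ and an
initial state $\psi^{(j)}$. We set $s_{j+1}=s_j+t_j+1$. We take $\Lambda_j$ so
large that
\begin{align}
\Lambda_j\ge e^{js_j},\qquad\|V_j\|_{C^{k_j}}\le1/j,\qquad
\|\psi^{(j)}\|_{H^N}\le\Lambda_j^{5N/k_j}\quad(1\le N\le j).
\label{eq:choice}
\end{align}
We also take the $\Lambda_j$ to increase so fast that $\beta=1+\sum_jf^{(j)}$
converges in $C^\infty$ to a positive function, that $g=\beta^{-2}g_0$ lies in the
given neighborhood of $g_0$, and that (\ref{eq:stage}) remains valid at every stage
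with $H_\beta$ in place of $H$. The last requirement is met by making
$\sum_{i>j}\|f^{(i)}\|_{C^2}$ smaller than the tolerance found at stage $j$.

Define
\[V(t,x)=\sum_{j=1}^\infty V_j(t-s_j,x).\]
The terms have disjoint supports in $t$. By (\ref{eq:choice}), $V$ is admissible and
tends to $0$ with all its derivatives. Let ${\mathcal U}(t)$ be the propagator of
(\ref{eq:Sv}) from time $0$ to time $t$, and put
\[v_j={\mathcal U}(s_j)^{-1}\psi^{(j)},\qquad t_j'=s_j+t_j\le3\Lambda_j^{20}.\]
The operators $e^{-itH_\beta}$ and $V(t)$ are uniformly bounded on $H^N$. Hence
Gronwall's inequality and (\ref{eq:choice}) give, for each fixed $N$,
\[\|v_j\|_{H^N}\le C_Ne^{C_Ns_j}\|\psi^{(j)}\|_{H^N}\le\Lambda_j^{o(1)}
\quad\mbox{as }j\to\infty.\]
On the other hand, by (\ref{eq:stage}), for $s>0$,
\[\|{\mathcal U}(t_j')v_j\|_{H^s}\ge\tfrac12\Lambda_j^{s(1-2/k_j)}.\]
Consequently, if $0<\gamma<s/20$, the linear maps
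\[(t_j')^{-\gamma}\,{\mathcal U}(t_j')\colon C^\infty(M)\to H^s(M),
\qquad j=1,2,\dots,\]
are not equicontinuous. By the Banach--Steinhaus theorem for the Fr\'echet space
$C^\infty(M)$, they are unbounded at each point of a residual set.

We intersect these sets over all rational $s$ and $\gamma$ with $0<\gamma<s/20$.
Since $t_j'\to\infty$, every $v_0$ in the intersection satisfies
\[\limsup_{t\to+\infty}\frac{\log\|{\mathcal U}(t)v_0\|_{H^s}}{\log t}\ge\frac s{20}\]
for all rational $s>0$, and then for all $s>0$ by the monotonicity of the Sobolev
norms in $s$. Setting $u=\beta v$, we obtain Theorem~\ref{main}.
\hfill$\square$

\end{document}
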